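\documentclass[10pt]{elsarticle}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rem}[thm]{Remark}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\WW}{\mathcal{W}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\hld}[1]{\mathcal{C}^{#1\text{-}\mathrm{hld}}}
\DeclareMathOperator{\Av}{Av}
\DeclareMathOperator*{\esssup}{ess\,sup}

\begin{document}
\begin{frontmatter}

\title{Large deviation principle for rough differential equations with bounded measurable drift}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
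We prove a small noise large deviation principle for elliptic rough differential equations whose drift is only bounded and measurable. The driver is a fractional Brownian motion with Hurst parameter $H\in(1/4,1/2)$, or with any $H\in(0,1/2)$ if the noise is additive. The rate of a path is the least Cameron--Martin energy of a control for which the path solves the associated Filippov differential inclusion. The proof combines the variational representation of fractional Brownian motion, the continuity of the rough solution map, and averaging over a fast motion that is created by the control at negligible cost. For every $H\in[1/2,1)$ we construct a bounded drift in the plane for which the equation is strongly well posed but has no large deviation principle at the Freidlin--Wentzell speed. Hence the principle holds for all bounded measurable drifts exactly when $H<1/2$.

\vskip 0.08in
\noindent{\bf AMS Math Classification.} 60F10, 60G22, 60L20, 34A60.
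\end{abstract}
\end{frontmatter}

\section{Introduction}\label{sec1}

This paper concerns the following rough differential equation (RDE) on $[0,T]$ with small noise:
\begin{equation}\label{main}
X^{\eps,\delta}_t=x_\eps+\int_0^t f^\delta(X^{\eps,\delta}_s)\,ds+\sqrt\eps\int_0^t\sigma(X^{\eps,\delta}_s)\,dB^H_s .
\end{equation}
The rough path (RP) $B^H$ is the lift of a $d$-dimensional fractional Brownian motion (FBM) $b^H$ with Hurst parameter $H$. The coefficient $\sigma:\R^m\to\R^{m\times d}$ is smooth and elliptic, and $x_\eps\to x$ in $\R^m$. The drift $f=f^0:\R^m\to\R^m$ is bounded and Borel measurable, and nothing more is assumed about it. For $\delta>0$, $f^\delta$ is a mollification of $f$ at scale $\delta$. We let $\eps\to0$ and $\delta=\delta(\eps)\to0$ with no relation between the two rates. The main case is $\delta\equiv0$. Discontinuous drifts occur, for instance, in models of dry friction and of switching feedback \cite{Fil}.

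For $H<1/2$ the noise makes \eqref{main} well posed although the noiseless equation is not. For additive noise this goes back to Nualart and Ouknine \cite{NO} and to Catellier and Gubinelli \cite{CG}. For multiplicative noise with $H\in(1/3,1/2)$, strong well-posedness was proved by Dareiotis, Gerencs\'er, L\^e and Ling \cite{DGLL}. Much less is known when $\eps\to0$. The natural candidate for the limit dynamics is the differential inclusion
\begin{equation}\label{incl}
\dot\varphi_t\in F(\varphi_t),\qquad \varphi_0=x,
\end{equation}
where $F(y)$ is Filippov's convex hull of the essential values of $f$ near $y$. For Brownian noise, the zero noise limits are known to solve \eqref{incl} \cite{BOQ}. For FBM, Gassiat and M\k{a}dry \cite{GM} identified the limit, with subexponential estimates, for a scalar drift with one power singularity.

Our aim is a large deviation principle (LDP) for \eqref{main}. A family $X^\eps$ in a metric space satisfies an LDP with a lower semicontinuous rate function $I$ if the following two bounds hold.
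\begin{itemize}
\item $\limsup_{\eps\to0}\eps\log\PP(X^\eps\in K)\le-\inf_K I$ for all closed sets $K$.
\item $\liminf_{\eps\to0}\eps\log\PP(X^\eps\in G)\ge-\inf_G I$ for all open sets $G$.
\end{itemize}
The rate function is good if its level sets are compact. Theorem \ref{thm1} gives an LDP in H\"older topology for every bounded measurable $f$ when $H<1/2$, with a good rate function obtained by adding a control to \eqref{incl}. Theorem \ref{thm2} shows that for each $H\ge1/2$ there is such an $f$ for which no LDP holds.

Already for Brownian motion, removing the continuity assumption from the Freidlin--Wentzell theorem \cite{FW} is a long-standing problem, known as the problem of discontinuous statistics. Dupuis, Ellis and Weiss \cite{DEW} proved a general upper bound by regularising the Hamiltonian from above. That bound is not sharp in general, and matching lower bounds have required geometric assumptions. Drifts that jump across a hyperplane were treated in \cite{KL,BDE,CS}, and scalar coefficients with one-sided limits everywhere in \cite{KS}. These proofs use the Markov structure near the discontinuity. For FBM, LDPs have been derived from the continuity of the solution map \cite{MS,FV} and by the weak convergence method \cite{BS}, and they have been extended to slow-fast systems \cite{IXY,GG,YX,YX2}. These results concern regular drifts. We know of no LDP for a discontinuous drift with $H\ne1/2$, even for a single jump on the line.

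The contraction principle is not available for \eqref{main}, because the solution is not a continuous function of the RP. We adapt instead the strategy that Yang and Xu \cite{YX} developed for slow-fast RDEs. They use the variational representation of Bou\'e and Dupuis \cite{BD} to pass to an equation driven by a Cameron--Martin translate of the RP. They then average the rapidly varying drift, and leave the rough integral to the continuity of the solution map. In \cite{YX} the fast motion is part of the model, and a control of bounded energy cannot change its statistics. In our problem the control has to create the fast motion, and for $H<1/2$ it can prescribe its statistics at vanishing cost.

The proof runs as follows. The solution of \eqref{main} solves a rough differential inclusion with a closed graph. Together with the variational representation, this gives the large deviation upper bound, a fractional analogue of the bound in \cite{DEW}. The lower bound needs two further ideas. First, the Cameron--Martin space is a Sobolev space of order $H+1/2<1$. In this space a solution of the controlled inclusion can be approximated by paths that rest at Lebesgue points of $f$ for almost all of the time. Rapid switching between these points reproduces any Filippov velocity. The switching is the classical chattering device of control theory; what is special to $H<1/2$ is that resting costs nothing in the limit. Second, a feedback control keeps the solution near such a path. Averaging over a small extra parameter in this control replaces $f(X_t)$ by its value at the Lebesgue point, with no regularity of $f$.

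Section \ref{sec2} collects the facts on FBM and RPs that we use. The assumptions and the two theorems are stated in Section \ref{sec3}, and the prior estimates are proved in Section \ref{sec4}. Sections \ref{sec5} and \ref{sec6} contain the proofs of Theorems \ref{thm1} and \ref{thm2}. The letters $c,C$ denote positive constants whose values may change between occurrences.

\section{Notations and Preliminaries}\label{sec2}

\noindent\textbf{Notations.} Paths are defined on $[0,T]$ and take values in a Euclidean space.
\begin{itemize}
\item \textbf{(Balls and averages)} $D(y,\rho)$ is the open ball of centre $y$ and radius $\rho$ in $\R^m$. We write $|E|$ for Lebesgue measure and $\Av_E g=|E|^{-1}\int_E g$. For $\xi\in\R^m$ we put $\ell^\xi_t=t\xi$.
\item \textbf{(H\"older and variation spaces)} $\hld{\gamma}$ is the space of $\gamma$-H\"older paths, with norm $\|g\|_\gamma=\|g\|_\infty+\sup_{s<t}|g_t-g_s|/(t-s)^\gamma$. The $q$-variation of $g$ on $[s,t]$ is $\|g\|_{q\text{-var};[s,t]}$.
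\item \textbf{(Sobolev space)} For $H<1/2$ and an interval $J$, set
\[
[g]_J^2=\iint_{J^2}\frac{|g_t-g_s|^2}{|t-s|^{2+2H}}\,ds\,dt,\qquad [g]=[g]_{[0,T]} .
\]
The continuous paths with $[g]<\infty$ form the space $\WW=W^{H+1/2,2}$.
\item \textbf{(Smooth functions)} $C_b^\infty$ consists of the smooth functions that are bounded together with all their derivatives.
\end{itemize}

\subsection{Fractional Brownian motion}

Filtrations satisfy the usual conditions. An $(\FF_t)$-FBM is a process $b^H_t=\int_0^tK_H(t,s)\,dw_s$, where $w$ is an $(\FF_t)$-Brownian motion in $\R^d$ and $K_H$ is the usual Volterra kernel \cite{DU}. The processes $b^H$ and $w$ generate the same filtration. The integral operator $K_H$ is an isometry from $L^2([0,T],\R^d)$ onto the Cameron--Martin space $\HH$, and its inverse is non-anticipative. Let $\mathcal A_b$ be the set of adapted processes whose paths lie in a deterministic bounded subset of $\HH$.

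Applied to $w$, Girsanov's theorem and the formula of \cite{BD} give the next statement; see \cite{DU,NO} and \cite[Proposition 2.1]{YX}.

\begin{prop}\label{var}
\emph{(i)} If $u\in\mathcal A_b$, then $b^H+u$ is an $(\FF_t)$-FBM under the probability measure
\[
d\QQ=\exp\Big(-\int_0^T\langle (K_H^{-1}u)_t,dw_t\rangle-\frac12\|u\|_\HH^2\Big)\,d\PP .
\]
\emph{(ii)} For the natural filtration and every bounded Borel function $G$ on path space,
\[
-\eps\log\E\, e^{-G(\sqrt\eps b^H)/\eps}=\inf_{u\in\mathcal A_b}\E\Big[G(\sqrt\eps b^H+u)+\frac12\|u\|^2_\HH\Big].
\]
\end{prop}

From now until the end of Section \ref{sec5} we assume $H<1/2$, except in Theorem \ref{thm2}. Put $q=(H+1/2)^{-1}$. The variation embedding of \cite{FV06} states that
\begin{equation}\label{morrey}
|g_t-g_s|\le\|g\|_{q\text{-var};[s,t]}\le C(t-s)^H[g]_{[s,t]},\qquad g\in\WW .
\end{equation}

\begin{lem}\label{cm}
We have $\HH=\{u\in\WW:u_0=0\}$, the norm $\|\cdot\|_\HH$ is equivalent to $[\,\cdot\,]$, and Lipschitz paths are dense in $\HH$. For every Lipschitz path $g$ and $\Delta>0$,
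\begin{gather}
\iint_{|t-s|\le\Delta}\frac{|g_t-g_s|^2}{|t-s|^{2+2H}}\,ds\,dt\le C\Delta^{1-2H}\|\dot g\|_{L^2}^2,
\quad\text{so that}\quad [g]\le C\|\dot g\|_{L^2},\label{near}\\
[g]^2\le C\|\dot g\|_\infty^{1+2H}\|g\|_\infty^{1-2H}.\label{interp}
\end{gather}
\end{lem}

\begin{proof}
By the spectral representation of FBM, $\HH$ consists of the restrictions to $[0,T]$ of the real paths
\[
u_t=c_H\int_\R(e^{it\lambda}-1)|\lambda|^{-H-1/2}a(\lambda)\,d\lambda,\qquad a\in L^2(\R),
\]
and $\|u\|_\HH$ is the least possible value of $\|a\|_{L^2}$. Since $H<1/2$, we have $\int_\R|e^{i\tau\lambda}-1|^2|\tau|^{-2-2H}d\tau=C|\lambda|^{1+2H}$. Plancherel's theorem gives $[u]_\R=C\|a\|_{L^2}$, and thus $[u]\le C\|u\|_\HH$. Conversely, a path $u\in\WW$ with $u_0=0$ has an extension to $W^{H+1/2,2}(\R)$ of norm at most $C[u]$. Its Fourier transform supplies a function $a$ with $\|a\|_{L^2}\le C[u]$. Mollifying the extension proves the density statement.

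For \eqref{near}, integrate $\int_0^{T-\tau}|g_{t+\tau}-g_t|^2dt\le\tau^2\|\dot g\|^2_{L^2}$ against $\tau^{-2-2H}d\tau$ over $(0,\Delta)$. For \eqref{interp}, use $|g_{t+\tau}-g_t|\le\min(\tau\|\dot g\|_\infty,2\|g\|_\infty)$ in the same way.
\end{proof}

\subsection{Rough path}

Let $H>1/4$ and $\sigma\in C_b^\infty$. Given $\beta\in(0,H)$, fix $\max(\beta,1/4)<\alpha<\alpha'<H$ with $\lfloor1/\alpha\rfloor=\lfloor1/\alpha'\rfloor$. Let $\Omega_\gamma$ be the space of geometric $\gamma$-H\"older RPs over $\R^d$, that is, the closure of the lifts of smooth paths. The trivial RP is denoted by $\one$.

Let $y\in\R^m$, $\Xi\in\Omega_\alpha$, and let $A$ be a Lipschitz path in $\R^m$ with $A_0=0$. We denote by $\Psi(y,A,\Xi)$ the solution of
\[
d\varphi=dA+\sigma(\varphi)\,d\Xi,\qquad\varphi_0=y,
\]
regarded as an RDE driven by the Young pairing of $\Xi$ and $A$. For $\alpha>1/3$ this is also the solution in the sense of controlled RPs \cite{FH}. We use the following known facts.

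\begin{itemize}
\item[\textbf{R1}.] \cite[Sections 9.4 and 10.3]{FV} The map $\Psi$ is non-anticipative. Suppose $y_n\to y$, $\Xi_n\to\Xi$ in $\Omega_\alpha$, and $A_n\to A$ uniformly with bounded Lipschitz constants. Then $\Psi(y_n,A_n,\Xi_n)\to\Psi(y,A,\Xi)$ in $\hld\alpha$. If $\Xi$ is the Young lift of $u\in\HH$, then $\Psi(y,A,\Xi)$ is the unique solution of the Young equation $\varphi=y+A+\int\sigma(\varphi)\,du$.
\item[\textbf{R2}.] \cite[Section 11.2]{FV} The solution of an RDE with $C_b^\infty$ vector fields is $C^1$ in the initial point. The derivative depends continuously on the driving RP, uniformly in time and in the initial point.
\item[\textbf{R3}.] \cite[Section 9.4]{FV} Let $p=1/\alpha'$ and $1/p+1/q'>1$. The translation $(\Xi,u)\mapsto T^u\Xi$ is continuous for the $p$-variation and $q'$-variation distances. With homogeneous norms for RPs,
\[
\|T^u\Xi\|_{p\text{-var};[s,t]}\le C\big(\|\Xi\|_{p\text{-var};[s,t]}+\|u\|_{q'\text{-var};[s,t]}\big).
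\]
The Young lift of $u$ is $T^u\one$. For Lipschitz $k$, the map $T^k$ is a homeomorphism of $\Omega_\alpha$ with inverse $T^{-k}$.
\item[\textbf{R4}.] \cite[Chapter 15]{FV} The canonical lift $B^H=\mathcal R(b^H)\in\Omega_{\alpha'}$ is a measurable, non-anticipative function of the path. The RP $B^\eps:=\mathcal R(\sqrt\eps b^H)$ is the dilation of $B^H$, so $B^\eps\to\one$ in $\Omega_{\alpha'}$ almost surely. Almost surely, $\mathcal R(\sqrt\eps b^H+u)=T^uB^\eps$ for all $u\in\HH$.
\item[\textbf{R5}.] \cite{CFV} If $\sigma(y)$ has rank $m$, then $\Psi(y,0,B^\eps)_t$ has a density for each $t>0$.
\end{itemize}

If $\sigma$ is constant, no lift is needed and we allow every $H\in(0,1/2)$. In that case we fix $\beta<\alpha<\alpha'<H$ and let $\Omega_\gamma$ be the closure in $\hld\gamma$ of the smooth paths starting at $0$. We set $\mathcal R(g)=g$, $T^u\Xi=\Xi+u$ and $\Psi(y,A,\Xi)=y+A+\sigma\Xi$. With these conventions, R1, R4, R5 and the next lemma are elementary.

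\begin{lem}\label{rp}
\emph{(i)} If $\Xi_n\to\one$ in $\Omega_{\alpha'}$ and $u_n\to u$ weakly in $\HH$, then $T^{u_n}\Xi_n\to T^u\one$ in $\Omega_\alpha$.

\emph{(ii)} For Lipschitz $k$ and a continuous path $\varphi$,
\begin{equation}\label{shift}
\varphi=\Psi(y,A,T^k\Xi)\quad\Longleftrightarrow\quad\varphi=\Psi\Big(y,A+\int_0^\cdot\sigma(\varphi)\,dk,\ \Xi\Big).
\end{equation}

\emph{(iii)} For fixed $A$, the map $\xi\mapsto\Psi(y,A+\ell^\xi,\Xi)_t$ is $C^1$ on $D(0,2)$. As $\Xi\to\one$ in $\Omega_\alpha$, its derivative converges to $tI_m$, uniformly in $y$, $t$ and $|\xi|\le1$.
\end{lem}

\begin{proof}
(i) By \eqref{morrey}, the $u_n$ are bounded in $q$-variation and converge uniformly. Hence they converge in $q'$-variation for every $q'>q$. Since $\alpha'+1/q>1$, we may choose $q'>q$ such that R3 applies. Thus $T^{u_n}\Xi_n\to T^u\one$ uniformly. By R3 and \eqref{morrey} the sequence is bounded in the $\alpha'$-H\"older norm, and interpolation gives the claim.

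(ii) The implication from left to right is clear for smooth $\Xi$, and it passes to the limit by R1 and R3. For the converse, apply this implication with $-k$ and $T^k\Xi$ in place of $k$ and $\Xi$.

(iii) Choose $\vartheta\in C_b^\infty$ with $\vartheta(\xi)=\xi$ on $D(0,2)$. Apply R2 to the system $d\varphi=dA+\vartheta(\eta)\,dt+\sigma(\varphi)\,d\Xi$, $d\eta=0$, started at $(y,\xi)$. For $\Xi=\one$ its solution is $\varphi_t=y+A_t+t\xi$.
\end{proof}

\section{Assumptions and Statement of the Main Results}\label{sec3}

We work under the following conditions.
\begin{itemize}
\item[\textbf{A1}.] $f$ is Borel measurable and $M:=\sup|f|<\infty$.
\item[\textbf{A2}.] $\sigma\sigma^{\mathrm T}\ge cI_m$ on $\R^m$ for some $c>0$.
\item[\textbf{A3}.] Either $H\in(1/4,1/2)$ and $\sigma\in C_b^\infty$, or $H\in(0,1/2)$ and $\sigma$ is constant.
\end{itemize}
Then $\sigma^+:=\sigma^{\mathrm T}(\sigma\sigma^{\mathrm T})^{-1}$ belongs to $C_b^\infty$, and $\sigma\sigma^+=I_m$. For $\delta>0$ let $f^\delta=f*\eta_\delta$, where $\eta_\delta$ is any smooth probability density supported in $D(0,\delta)$. We have $|f^\delta|\le M$, and $f^\delta\to f$ in $L^1_{\mathrm{loc}}$ as $\delta\to0$.

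\begin{defn}
A solution of \eqref{main} is a continuous adapted process $X$, on a filtered probability space carrying an $(\FF_t)$-FBM, such that almost surely
\[
X=\Psi\Big(x_\eps,\int_0^\cdot f^\delta(X_s)\,ds,\ B^\eps\Big).
\]
\end{defn}

Lemma \ref{gir} below shows that a solution exists and is unique in law. Our results therefore apply to the strong solution whenever one exists.

For $r\ge0$ and $y,p\in\R^m$, define
\[
h_r(y,p)=\lim_{\rho\downarrow r}\ \esssup_{D(y,\rho)}\,\langle p,f\rangle,\qquad
F_r(y)=\{v:\langle p,v\rangle\le h_r(y,p)\text{ for all }p\}.
\]
The function $h_r(y,p)$ is nondecreasing in $r$, upper semicontinuous in $(r,y)$, and $M$-Lipschitz in $p$. Every $v\in F_r(y)$ satisfies $|v|\le M$. For $\delta>0$ we have $f^\delta(y)\in F_\delta(y)$ for all $y$.

Let $\LL$ be the set of $y$ such that $\Av_{D(y,\rho)}|f-f(y)|\to0$ as $\rho\to0$. Its complement is Lebesgue null. On an open ball, the essential supremum of $\langle p,f\rangle$ equals its supremum over the points of $\LL$ in that ball. Hence $F:=F_0$ is Filippov's set-valued map \cite{Fil}:
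\begin{equation}\label{fil}
F(y)=\bigcap_{\rho>0}\overline{\mathrm{conv}}\,f\big(\LL\cap D(y,\rho)\big).
\end{equation}
In particular, $f(y)\in F(y)$ for $y\in\LL$.

For $\Xi\in\Omega_\alpha$, let $S_r(\Xi)$ be the set of paths $\varphi=\Psi(y,A,\Xi)$ such that $|y-x|\le r$ and $\dot A_t\in F_r(\varphi_t)$ for almost every $t$. For $u\in\HH$, the elements of $S_0(T^u\one)$ are the solutions of the \emph{skeleton inclusion}
\begin{equation}\label{skel}
\varphi_t=x+\int_0^tv_s\,ds+\int_0^t\sigma(\varphi_s)\,du_s,\qquad v_t\in F(\varphi_t)\ \text{ for a.e. }t .
\end{equation}
The set $S_0(\one)$ of solutions of \eqref{incl} is nonempty by Filippov's existence theorem \cite{Fil}.

\begin{thm}\label{thm1}
Assume \textbf{A1}--\textbf{A3} and let $0<\beta<H$. Let $x_\eps\to x$ and $0\le\delta(\eps)\to0$ as $\eps\to0$. Then $X^{\eps,\delta}$ satisfies an LDP on $\hld\beta([0,T],\R^m)$ with the good rate function
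\[
I(\varphi)=\inf\Big\{\frac12\|u\|_\HH^2\ :\ u\in\HH\text{ and }\varphi\text{ solves \eqref{skel}}\Big\},\qquad\inf\emptyset=\infty .
\]
\end{thm}

\begin{rem}\rm
(a) If $f$ is continuous, then $F=\{f\}$ and $I$ is the usual rate function. In general, $I$ does not depend on whether or how $f$ is mollified.

(b) The infimum is attained when it is finite (Step 1 of Section \ref{sec5}). So $I(\varphi)=0$ if and only if $\varphi$ solves \eqref{incl}. Thus $X^{\eps,\delta}$ concentrates exponentially fast on the set of Filippov solutions, and every neighbourhood of every Filippov solution has probability $e^{-o(1/\eps)}$.

(c) Take $m=d=1$, $\sigma=1$, $x=0$ and $f=\operatorname{sign}$. For $H<1/2$ the constant path $0$ has rate $0$. For $H=1/2$ it has rate $T/2$ \cite{KS}.

(d) Take $m=d=1$ and $\sigma=1$. Let $f=\pm1$, with both values taken on a set of positive measure in every interval. Then $F\equiv[-1,1]$. So $2I(\varphi)$ is the squared $\HH$-distance from $\varphi-x$ to the set of $1$-Lipschitz paths starting at $0$.
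\end{rem}

Example (c) shows that the formula for $I$ does not extend to $H=1/2$. Our second result shows that the LDP itself does not extend to any $H\ge1/2$.

\begin{thm}\label{thm2}
Let $H\in[1/2,1)$. There is a bounded Borel map $f:\R^2\to\R^2$, smooth outside a line, with the following properties.
\begin{itemize}
\item[\emph{(i)}] For each $\eps\in(0,1]$, the equation $X^\eps_t=\int_0^tf(X^\eps_s)\,ds+\sqrt\eps\,b^H_t$ has a strong solution, and pathwise uniqueness holds.
\item[\emph{(ii)}] The family $X^\eps$ does not satisfy an LDP with any rate function, either in the uniform topology or in $\hld\beta$ with $\beta<H$.
\end{itemize}
\end{thm}

\section{Prior estimates}\label{sec4}

In this section \textbf{A1}--\textbf{A3} are in force. Let $\mathcal X$ be the closure of $\hld\alpha$ in $\hld\beta$. It is a Polish space, and it contains all the $\R^m$-valued paths considered below. For a bounded continuous function $\Phi:\mathcal X\to\R$, put
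\[
\mathcal E_\eps(\Phi)=-\eps\log\E\,e^{-\Phi(X^{\eps,\delta})/\eps}.
\]
The first lemma deals with the controlled equation. Its part (i) follows the Girsanov argument of \cite{NO}.

\begin{lem}\label{gir}
\emph{(i)} Equation \eqref{main} has a solution, which is unique in law. Almost surely,
\begin{equation}\label{inS}
X^{\eps,\delta}\in S_{r(\eps)}(B^\eps),\qquad r(\eps):=\max(\delta,|x_\eps-x|).
\end{equation}
\emph{(ii)} Let $u$ be an adapted Lipschitz process with $u_0=0$ and with $|\dot u|$ bounded by a deterministic constant. Let $Z$ be a continuous adapted process satisfying
\begin{equation}\label{contr}
Z=\Psi\Big(x_\eps,\int_0^\cdot f^\delta(Z_s)\,ds,\ T^uB^\eps\Big).
\end{equation}
Then $\mathcal E_\eps(\Phi)\le\E[\Phi(Z)+\frac12\|u\|_\HH^2]$.
\end{lem}

\begin{proof}
(i) For a continuous adapted process $X$, put $k(X)=\int_0^\cdot(\sigma^+f^\delta)(X_s)\,ds$. It belongs to $\mathcal A_b$ by \eqref{near}. By \eqref{shift} and R4, $X$ is a solution if and only if
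\[
X=\Psi\big(x_\eps,0,\mathcal R(\sqrt\eps\,\hat b)\big),\qquad\hat b=b^H+\eps^{-1/2}k(X).
\]
For existence, start from an FBM $\hat b$ and define $X$ by the first formula. By Proposition \ref{var}(i), the process $b^H:=\hat b-\eps^{-1/2}k(X)$ is an FBM under an equivalent measure.

Conversely, let $X$ be any solution. Then $\hat b$ is an FBM under an equivalent measure $\QQ$. If $\hat w$ is the corresponding Brownian motion, then
\[
\frac{d\PP}{d\QQ}=\exp\Big(\eps^{-1/2}\int_0^T\langle(K_H^{-1}k(X))_t,d\hat w_t\rangle-\frac1{2\eps}\|k(X)\|^2_\HH\Big).
\]
Both $X$ and this density are fixed measurable functions of $\hat b$. This determines the law of $X$.

By R5 and the equivalence of $\PP$ and $\QQ$, the variable $X_t$ has a density for $t>0$. By Fubini's theorem, almost surely $X_t\in\LL$ for almost every $t$. This gives \eqref{inS} for $\delta=0$. For $\delta>0$, use $f^\delta(y)\in F_\delta(y)$.

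(ii) Apply Proposition \ref{var}(i) to $\eps^{-1/2}u$. By R4, under the resulting measure $Z$ solves \eqref{main} with driver $b^H+\eps^{-1/2}u$. Uniqueness in law gives
\[
\E\,e^{-\Phi(X^{\eps,\delta})/\eps}=\E\exp\Big(-\frac{\Phi(Z)}\eps-\frac{\|u\|_\HH^2}{2\eps}-\frac1{\sqrt\eps}\int_0^T\langle(K_H^{-1}u)_t,dw_t\rangle\Big).
\]
The stochastic integral has mean zero, so the claim follows from Jensen's inequality.
\end{proof}

The next lemma takes the place of the continuity of the solution map.

\begin{lem}\label{closed}
Let $r_n\to r$, $\Xi_n\to\Xi$ in $\Omega_\alpha$, and $\varphi^n\in S_{r_n}(\Xi_n)$. Then a subsequence of $(\varphi^n)$ converges in $\hld\alpha$ to an element of $S_r(\Xi)$.
\end{lem}

\begin{proof}
Write $\varphi^n=\Psi(y_n,A_n,\Xi_n)$. The $A_n$ are $M$-Lipschitz. Along a subsequence, $y_n\to y$ with $|y-x|\le r$, and $A_n\to A$ uniformly. By R1, $\varphi^n\to\varphi:=\Psi(y,A,\Xi)$. Fatou's lemma and upper semicontinuity give, for $s<t$ and $p\in\R^m$,
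\[
\langle p,A_t-A_s\rangle\le\limsup_{n\to\infty}\int_s^th_{r_n}(\varphi^n_\tau,p)\,d\tau\le\int_s^th_r(\varphi_\tau,p)\,d\tau .
\]
Differentiate this inequality for $p$ in a countable dense set. Since $h_r$ is continuous in $p$, we get $\dot A_t\in F_r(\varphi_t)$ for almost every $t$.
\end{proof}

\begin{lem}\label{mult}
Let $g\in\WW$ and let $a$ be a matrix-valued path. Suppose that $a$ is constant, or that $a\in\hld\alpha$ with $\alpha>1/4$. Then $\big[\int_0^\cdot a\,dg\big]\le C\|a\|_\alpha[g]$.
\end{lem}

\begin{proof}
The constant case is trivial. In the other case $\alpha+1/q>1$, so the Young--Lo\`eve estimate and \eqref{morrey} give
\[
\Big|\int_s^ta\,dg\Big|\le\|a\|_\infty|g_t-g_s|+C\|a\|_\alpha(t-s)^{\alpha+H}[g]_{[s,t]} .
\]
By Fubini's theorem, $\int_0^{T-\tau}[g]^2_{[s,s+\tau]}\,ds\le\tau[g]^2$. Therefore
\[
\iint_{s<t}\frac{(t-s)^{2\alpha+2H}[g]^2_{[s,t]}}{(t-s)^{2+2H}}\,ds\,dt\le[g]^2\int_0^T\tau^{2\alpha-1}d\tau\le C[g]^2 .\qedhere
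\]
\end{proof}

We now come to the main deterministic estimate. It relies on $H<1/2$ through \eqref{near} and \eqref{interp}.

\begin{lem}\label{relax}
Let $u\in\HH$ and let $\varphi$ solve \eqref{skel}. There are Lipschitz paths $\psi^n$ and $k^n$, with $\psi^n_0=x$ and $k^n_0=0$, and Borel sets $P_n\subset[0,T]$ such that:
\begin{itemize}
\item[\emph{(i)}] $\psi^n_t\in\LL$ for all $t\in P_n$, and $|[0,T]\setminus P_n|\to0$;
\item[\emph{(ii)}] $\psi^n\to\varphi$ in $\hld H$;
\item[\emph{(iii)}] $u^n\to u$ in $\HH$, where $u^n_0=0$ and
\[
\dot u^n=\dot k^n+\sigma^+(\psi^n)\big(\dot\psi^n-1_{P_n}f(\psi^n)-\sigma(\psi^n)\dot k^n\big).
\]
\end{itemize}
\end{lem}

\begin{proof}
Put $V=\int_0^\cdot v_s\,ds$. By R1, $\varphi\in\hld\alpha$. Then Lemma \ref{mult} and \eqref{near}, applied in \eqref{skel}, show that $\varphi\in\WW$. Let $\Delta=T/n$ and $J_i=[(i-1)\Delta,i\Delta]$ for $1\le i\le n$. Set
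\[
\omega_n=\iint_{|t-s|\le2\Delta}\frac{|\varphi_t-\varphi_s|^2}{|t-s|^{2+2H}}\,ds\,dt,\qquad
\theta=\theta_n=\min\Big(\frac14,\sqrt{\omega_n+1/n}\Big).
\]
Since $\varphi\in\WW$, we have $\omega_n\to0$. Hence $\theta_n\to0$ and $\omega_n/\theta_n\to0$.

Choose $t_i\in J_i$ such that $v_{t_i}\in F(\varphi_{t_i})$ and
\[
\int_{J_i}|v_t-v_{t_i}|\,dt\le\frac1\Delta\iint_{J_i^2}|v_t-v_s|\,ds\,dt .
\]
The sum over $i$ of the right-hand sides is a seminorm of $v$ bounded by $2\|v\|_{L^1}$, and it tends to $0$ when $v$ is continuous. By density,
\begin{equation}\label{en}
e_n:=\sum_{i=1}^n\int_{J_i}|v_t-v_{t_i}|\,dt\to0 .
\end{equation}

\emph{A path that rests most of the time.} Let $z_0=x$ and $z_i=\varphi_{t_i}$. On $J_i$, let $\chi$ move linearly from $z_{i-1}$ to $z_i$ during an initial interval of length $\theta\Delta$, and then stay at $z_i$. Put $\gamma_i=[\varphi]_{J_{i-1}\cup J_i}$, with $J_0=\{0\}$. Then $\sum_i\gamma_i^2\le2\omega_n$. Both $z_{i-1}$ and $z_i$ are values of $\varphi$ on $J_{i-1}\cup J_i$. So \eqref{morrey} gives
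\[
|z_i-z_{i-1}|+\sup_{J_i}|\chi-\varphi|\le C\Delta^H\gamma_i .
\]
It follows that
\[
\|\dot\chi\|^2_{L^2}\le C\Delta^{2H-1}\omega_n/\theta,\qquad\|\chi-\varphi\|_{L^2}^2\le C\Delta^{1+2H}\omega_n .
\]
Split the double integral defining $[\chi-\varphi]^2$ at $|t-s|=\Delta$. Using \eqref{near} for $\chi$ near the diagonal, we obtain
\begin{equation}\label{coarse}
[\chi-\varphi]^2\le2\omega_n+C\Delta^{1-2H}\|\dot\chi\|_{L^2}^2+C\Delta^{-1-2H}\|\chi-\varphi\|^2_{L^2}\le C\,\frac{\omega_n}{\theta_n}\to0 .
\end{equation}

\emph{Switching between Lebesgue points.} Let $\rho=\theta\Delta/(2n(m+2))$. By \eqref{fil} and Carath\'eodory's theorem, there are points $y_{i0},\dots,y_{im}\in\LL\cap D(z_i,\rho)$ and weights $\pi_{ij}\ge0$ with
\[
\sum_{j=0}^m\pi_{ij}=1,\qquad\Big|\sum_{j=0}^m\pi_{ij}f(y_{ij})-v_{t_i}\Big|\le\frac1n .
\]
Define a continuous path $\zeta$ on $J_i$ as follows. It vanishes on the initial interval of length $\theta\Delta$. It then visits $y_{i0}-z_i,\dots,y_{im}-z_i$ in this order and returns to $0$. Each of these $m+2$ moves is linear and takes time $\theta\Delta/(m+2)$. At $y_{ij}-z_i$ the path rests for a time $\pi_{ij}(1-2\theta)\Delta$. These durations add up to $\Delta$, and $\|\dot\zeta\|_\infty\le1/n$ by the choice of $\rho$.

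Let $\psi^n=\chi+\zeta$, and let $P_n$ be the union of the resting intervals of $\zeta$ at the points $y_{ij}-z_i$. On $P_n$ the path $\psi^n$ takes the values $y_{ij}$, and $|[0,T]\setminus P_n|=2\theta_nT$. This proves (i). By \eqref{coarse} and \eqref{near}, $[\psi^n-\varphi]\to0$. Since $\psi^n_0=\varphi_0$, (ii) follows from \eqref{morrey}.

\emph{Convergence of the controls.} Let $V^n=\int_0^\cdot1_{P_n}f(\psi^n)\,dt$. Its increment over $J_i$ equals $(1-2\theta)\Delta\sum_j\pi_{ij}f(y_{ij})$. By \eqref{en},
\[
\|V^n-V\|_\infty\le T(2M\theta_n+1/n)+e_n+2M\Delta\to0 .
\]
Both $V^n$ and $V$ are $M$-Lipschitz, so \eqref{interp} gives $[V^n-V]\to0$.

Choose Lipschitz paths $k^n\to u$ in $\HH$ and put $R^n=\psi^n-x-V^n-\int\sigma(\psi^n)\,dk^n$. By \eqref{skel},
\[
R^n=(\psi^n-\varphi)-(V^n-V)-\int\sigma(\psi^n)\,d(k^n-u)-\int\big(\sigma(\psi^n)-\sigma(\varphi)\big)\,du .
\]
By (ii), $\sigma(\psi^n)\to\sigma(\varphi)$ in $\hld\alpha$, and $\sigma^+(\psi^n)$ is bounded in $\hld\alpha$. Lemma \ref{mult} therefore gives $[R^n]\to0$. Since $u^n=k^n+\int\sigma^+(\psi^n)\,dR^n$, a second application of Lemma \ref{mult} proves (iii).
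\end{proof}

The last lemma is the averaging estimate for the drift along the controlled process.

\begin{lem}\label{aver}
Let $\psi$ be a Lipschitz path with $\psi_0=x$, and let $P\subset[0,T]$ be a Borel set on which $\psi_t\in\LL$. For $|\xi|\le1$ define
\begin{equation}\label{Z}
Z^{\eps,\xi}=\Psi\big(x_\eps,\ \psi-x+\ell^\xi,\ B^\eps\big).
\end{equation}
Then, almost surely,
\begin{equation}\label{Zconv}
\lim_{\eps\to0}\sup_{|\xi|\le1}\|Z^{\eps,\xi}-\psi-\ell^\xi\|_\alpha=0 .
\end{equation}
Moreover,
\begin{equation}\label{Zav}
\lim_{\rho\to0}\limsup_{\eps\to0}\ \Av_{\xi\in D(0,\rho)}\E\int_P\big|f^{\delta}(Z^{\eps,\xi}_t)-f(\psi_t)\big|\,dt=0 .
\end{equation}
\end{lem}

\begin{proof}
The limit \eqref{Zconv} follows from R1, R4 and the compactness of the closed unit ball.

Fix $\rho\in(0,1)$, a time $t\in P$ with $t>0$, and a realisation for which $B^\eps\to\one$. By Lemma \ref{rp}(iii) and \eqref{Zconv}, for all small $\eps$ and all $|\xi|\le1$,
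\[
|\partial_\xi Z^{\eps,\xi}_t-tI_m|\le t/2,\qquad|Z_t^{\eps,\xi}-\psi_t-t\xi|\le\rho t ,
\]
where the first norm is the operator norm. Hence $\xi\mapsto Z_t^{\eps,\xi}$ is injective on $D(0,\rho)$ and maps this ball into $D(\psi_t,2\rho t)$. Its Jacobian determinant is at least $(t/2)^m$ in absolute value. A change of variables gives
\[
\Av_{\xi\in D(0,\rho)}\big|f^\delta(Z_t^{\eps,\xi})-f(\psi_t)\big|\le4^m\Av_{D(\psi_t,2\rho t)}\big|f^\delta-f(\psi_t)\big| .
\]
The left-hand side is at most $2M$, and $f^\delta\to f$ in $L^1_{\mathrm{loc}}$. By Fatou's lemma, the $\limsup$ in \eqref{Zav} is at most
\[
4^m\int_P\Av_{D(\psi_t,2\rho t)}|f-f(\psi_t)|\,dt .
\]
Since $\psi_t\in\LL$ on $P$, this tends to $0$ as $\rho\to0$ by dominated convergence.
\end{proof}

\section{Proof of Theorem \ref{thm1}}\label{sec5}

On a Polish space, an LDP with a good rate function is equivalent to the Laplace principle \cite[Section 1.2]{DE}. Since $\mathcal X$ is closed in $\hld\beta$, it suffices to show that $I$ is good and that, for every bounded continuous $\Phi:\mathcal X\to\R$,
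\begin{equation}\label{laplace}
\lim_{\eps\to0}\mathcal E_\eps(\Phi)=\mathcal I:=\inf_{\varphi}\{\Phi(\varphi)+I(\varphi)\}.
\end{equation}
Note that $\mathcal I\le\|\Phi\|_\infty$, because $S_0(\one)\ne\emptyset$. The proof has three steps.

\medskip\noindent\textbf{Step 1.} We first draw two deterministic consequences of Lemma \ref{closed}. Suppose that $r_n\to0$, that $\Xi_n\to\one$ in $\Omega_{\alpha'}$, that $(u_n)$ is bounded in $\HH$, and that $\varphi^n\in S_{r_n}(T^{u_n}\Xi_n)$. By Lemmas \ref{rp}(i) and \ref{closed}, along a subsequence,
\begin{equation}\label{sub}
u_n\to u\text{ weakly},\qquad\varphi^n\to\varphi\in S_0(T^u\one),\qquad I(\varphi)\le\tfrac12\|u\|^2_\HH\le\liminf\tfrac12\|u_n\|_\HH^2 .
\end{equation}
Taking $r_n=0$ and $\Xi_n=\one$ shows that the level sets of $I$ are compact. It also shows that the infimum defining $I$ is attained when it is finite.

Next, define
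\[
\Phi_r(\Xi)=\min\Big(\|\Phi\|_\infty,\ \inf_{\varphi\in S_r(\Xi)}\Phi(\varphi)\Big),\qquad\Xi\in\Omega_\alpha .
\]
This function is bounded. By Lemma \ref{closed} it is lower semicontinuous, and hence Borel. We claim that for each $\kappa>0$ there are $r_\kappa>0$ and a neighbourhood $\mathcal U$ of $\one$ in $\Omega_{\alpha'}$ such that
\begin{equation}\label{claim}
\Phi_r(T^u\Xi)+\tfrac12\|u\|_\HH^2\ge\mathcal I-\kappa\qquad\text{for all }r\le r_\kappa,\ \Xi\in\mathcal U,\ u\in\HH .
\end{equation}
Otherwise \eqref{claim} fails along some $r_n\to0$, $\Xi_n\to\one$ and $u_n\in\HH$. Since $\mathcal I\le\|\Phi\|_\infty$, the $u_n$ are bounded and $\Phi_{r_n}(T^{u_n}\Xi_n)<\|\Phi\|_\infty$. So there are $\varphi^n\in S_{r_n}(T^{u_n}\Xi_n)$ with $\Phi(\varphi^n)+\frac12\|u_n\|_\HH^2<\mathcal I-\kappa$. Then \eqref{sub} yields a path with $\Phi(\varphi)+I(\varphi)\le\mathcal I-\kappa$, which is impossible.

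\medskip\noindent\textbf{Step 2.} We prove that $\liminf_{\eps\to0}\mathcal E_\eps(\Phi)\ge\mathcal I$. By \eqref{inS}, $\Phi(X^{\eps,\delta})\ge\Phi_{r(\eps)}(B^\eps)$ almost surely. Apply Proposition \ref{var}(ii) to $G=\Phi_{r(\eps)}\circ\mathcal R$, and use R4 and \eqref{claim}. Once $r(\eps)\le r_\kappa$, we obtain
\begin{align*}
\mathcal E_\eps(\Phi)&\ge\inf_{u\in\mathcal A_b}\E\Big[\Phi_{r(\eps)}(T^uB^\eps)+\tfrac12\|u\|^2_\HH\Big]\\
&\ge(\mathcal I-\kappa)\,\PP(B^\eps\in\mathcal U)-\|\Phi\|_\infty\,\PP(B^\eps\notin\mathcal U).
\end{align*}
Since $B^\eps\to\one$ almost surely, the right-hand side tends to $\mathcal I-\kappa$. Now let $\kappa\to0$.

\medskip\noindent\textbf{Step 3.} We prove that $\limsup_{\eps\to0}\mathcal E_\eps(\Phi)\le\mathcal I$. Let $u\in\HH$ and let $\varphi$ solve \eqref{skel}. Take $\psi^n,k^n,P_n,u^n$ from Lemma \ref{relax}. Fix $n$ and write $\psi,k,P$ for $\psi^n,k^n,P_n$.

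For $|\xi|\le1$ let $Z=Z^{\eps,\xi}$ be the process \eqref{Z}. Define a feedback control by $u_0^{\eps,\xi}=0$ and
\[
\dot u^{\eps,\xi}=\dot k+\sigma^+(Z)\big(\dot\psi+\xi-f^\delta(Z)-\sigma(Z)\dot k\big).
\]
It is adapted, and its derivative is bounded by a deterministic constant. Moreover,
\[
f^\delta(Z)+\sigma(Z)\dot u^{\eps,\xi}=\dot\psi+\xi .
\]
By \eqref{shift}, the pair $(Z,u^{\eps,\xi})$ therefore satisfies \eqref{contr}. Apply Lemma \ref{gir}(ii) for each $\xi$ and average over $\xi$. For $\rho\in(0,1)$ this gives
\begin{equation}\label{upper}
\mathcal E_\eps(\Phi)\le\Av_{\xi\in D(0,\rho)}\E\Big[\Phi(Z^{\eps,\xi})+\tfrac12\|u^{\eps,\xi}\|^2_\HH\Big].
\end{equation}

To estimate the energy, write
\begin{align*}
\dot u^{\eps,\xi}-\dot u^n={}&\big(\sigma^+(Z)-\sigma^+(\psi)\big)\big(\dot\psi-1_Pf(\psi)\big)-\big((\sigma^+\sigma)(Z)-(\sigma^+\sigma)(\psi)\big)\dot k\\
&+\sigma^+(Z)\xi-\sigma^+(Z)\big(f^\delta(Z)-1_Pf(\psi)\big).
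\end{align*}
By \eqref{near} and $|f|,|f^\delta|\le M$,
\begin{align*}
\|u^{\eps,\xi}-u^n\|_\HH^2\le{}&C_n\big(\min(1,\|Z-\psi\|^2_\infty)+|\xi|^2\big)\\
&+C\int_P|f^\delta(Z_t)-f(\psi_t)|\,dt+C\,|[0,T]\setminus P| ,
\end{align*}
where $C$ does not depend on $n$. Lemma \ref{aver} now shows that
\[
\limsup_{\rho\to0}\limsup_{\eps\to0}\Av_{\xi\in D(0,\rho)}\E\|u^{\eps,\xi}-u^n\|_\HH^2\le C\,|[0,T]\setminus P_n| .
\]
By \eqref{Zconv}, the average of $\E\,\Phi(Z^{\eps,\xi})$ tends to $\Phi(\psi^n)$ in the same iterated limit. So \eqref{upper} and Minkowski's inequality give
\[
\limsup_{\eps\to0}\mathcal E_\eps(\Phi)\le\Phi(\psi^n)+\tfrac12\Big(\|u^n\|_\HH+C\,|[0,T]\setminus P_n|^{1/2}\Big)^2 .
\]
By Lemma \ref{relax}, the right-hand side converges to $\Phi(\varphi)+\frac12\|u\|_\HH^2$ as $n\to\infty$. Taking the infimum over $(u,\varphi)$ completes the proof of \eqref{laplace}, and of the theorem. \qed

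\section{Proof of Theorem \ref{thm2}}\label{sec6}

Let $H\in[1/2,1)$. Rapidly oscillating coefficients are known to change small noise rate functions \cite{Bal,FS}. We place such oscillations on a lacunary sequence of scales, so that they are averaged out along one sequence of noise levels and resolved along another.

We use two standard properties of the kernel for $H\ge1/2$ \cite{DU}. First, $K_H(t,s)\ge c(t-s)^{H-1/2}$. So, given $\FF_s$, each coordinate of $b^H_t$ is Gaussian with variance at least $c(t-s)^{2H}$. Second, the elements of $\HH$ are absolutely continuous, with
\begin{equation}\label{H1}
\|\dot u\|_{L^2}\le C_H\|u\|_\HH .
\end{equation}

Call a real process $Y$ \emph{$\eps$-admissible} if $Y=A+\sqrt\eps\,b^{H,2}$, where $b^{H,2}$ is the second coordinate of $b^H$ and $A$ is adapted and $1$-Lipschitz with $A_0=0$. Put $O_Y(a)=|\{t\le T:|Y_t|\le a\}|$. The following lemma uses the conditioning argument that is common in regularisation by noise; compare \cite{CG,Le}.

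\begin{lem}\label{osc}
Fix $\eps\in(0,1]$. Uniformly over $\eps$-admissible processes $Y$,
\[
\E\,O_Y(a)\le C\eps^{-1/2}a^{1-H}\quad(0<a\le1),\qquad
\lim_{\lambda\to\infty}\E\sup_{t\le T}\Big|\int_0^te^{i\lambda Y_s}ds\Big|=0 .
\]
The constant $C$ does not depend on $\eps$.
\end{lem}

\begin{proof}
If $t\ge a$ and $|Y_t|\le a$, then $|A_{t-a}+\sqrt\eps\,b_t^{H,2}|\le2a$. Given $\FF_{t-a}$, this event has probability at most $Ca/(\sqrt\eps\,a^H)$. Integration in $t$ gives the first bound.

For the second, take $\gamma\in(1,1/H)$ and $\tau=\lambda^{-\gamma}$. For $s\ge\tau$, replacing $A_s$ by $A_{s-\tau}$ gives
\[
\big|\E[e^{i\lambda Y_s}\mid\FF_{s-\tau}]\big|\le\lambda\tau+\exp(-c\eps\lambda^2\tau^{2H})=:\kappa_\lambda ,
\]
and $\kappa_\lambda\to0$. Expanding the square, we get $\E|\int_0^te^{i\lambda Y_s}ds|^2\le2T\tau+T^2\kappa_\lambda$ for every $t\le T$. The integral is $1$-Lipschitz in $t$, so the supremum is handled by a finite grid.
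\end{proof}

To a Borel function $g:\R\to[-1,1]$ we associate the drift
\[
f_g(x_1,x_2)=\big(g(x_2)^2,\ g(x_2)\big).
\]
The second coordinate of any solution with drift $f_g$ is $\eps$-admissible. Put
\[
\varphi^*_t=(t/2,0),\qquad r_0=T/16,\qquad c_0=T/(256\,C_H^2).
\]

\medskip\noindent\textbf{Step 1.} We prove a lower bound on the cost of staying near $\varphi^*$ that is uniform over smooth drifts. Let $g:\R\to[-1,1]$ be smooth with compact support. By Schilder's theorem for FBM and the contraction principle, the solutions with drift $f_g$ satisfy an LDP in the uniform topology. The rate function is $\frac12\|u\|_\HH^2$, where $u=\varphi-\int_0^\cdot f_g(\varphi_s)\,ds$.

Suppose that $u\in\HH$ and $\|\varphi-\varphi^*\|_\infty\le2r_0$. Write $\varphi=(\varphi^1,\varphi^2)$, $u=(u^1,u^2)$ and $Q=\int_0^Tg(\varphi^2_t)^2dt$. The first coordinate gives
\[
Q=\varphi^1_T-u^1_T\ge T/2-2r_0-\sqrt T\|\dot u\|_{L^2}.
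\]
The second coordinate and the chain rule give
\[
Q=\int_0^{\varphi_T^2}g(y)\,dy-\int_0^Tg(\varphi_t^2)\,\dot u^2_t\,dt\le2r_0+\sqrt T\|\dot u\|_{L^2}.
\]
Hence $\|\dot u\|_{L^2}\ge\sqrt T/8$. By \eqref{H1}, $\frac12\|u\|^2_\HH\ge2c_0$. The LDP upper bound shows that the solution $X$ with drift $f_g$ satisfies
\begin{equation}\label{cost}
\PP\big(\|X-\varphi^*\|_\infty\le2r_0\big)\le e^{-c_0/\eps}\qquad\text{for all sufficiently small }\eps .
\end{equation}
The threshold for $\eps$ depends on $g$, but $c_0$ and $r_0$ do not.

\medskip\noindent\textbf{Step 2.} We construct the drift by induction, starting from $a_1=1$ and $g_0=0$. Suppose that $g_{n-1}:\R\to[-1,1]$ is smooth, has compact support, and vanishes on $[-a_n,a_n]$. We make three choices.

(a) By Lemma \ref{osc} we can choose first $\eps_n<1/n$, then $a_n'\in(0,a_n/4)$, and then $\lambda_n$, such that for every $\eps_n$-admissible $Y$ the variable
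\[
\Theta_n=\sqrt{\eps_n}\,\|b^H\|_\infty+2O_Y(2a_n')+\sum_{j=1}^2\sup_{t\le T}\Big|\int_0^t\cos(j\lambda_nY_s)\,ds\Big|
\]
satisfies $\E\,\Theta_n\le a_n/(2n)$. Take a smooth $\vartheta_n:\R\to[0,1]$ that is supported in $\{a_n'<|y|<a_n\}$ and equals $1$ on $\{2a'_n\le|y|\le a_n/2\}$. Put
\[
g_n(y)=g_{n-1}(y)+\vartheta_n(y)\cos(\lambda_ny).
\]
Let $X^{n,\eps}$ be the solution with drift $f_{g_n}$, and let $L_n$ be the Lipschitz constant of this drift.

(b) Choose $\eps_n'<1/n$ such that \eqref{cost} holds for $X^{n,\eps_n'}$.

(c) Let $0<a\le a_n'$, and let $\tilde g:\R\to[-1,1]$ be a Borel function equal to $g_n$ outside $[-a,a]$. Let $\tilde X$ be any adapted solution with drift $f_{\tilde g}$ and noise $\sqrt\eps\,b^H$, and let $\tilde Y$ be its second coordinate. Gronwall's inequality gives $\|\tilde X-X^{n,\eps}\|_\infty\le2e^{L_nT}O_{\tilde Y}(a)$. By Lemma \ref{osc} we can choose $a=a_{n+1}\le a_n'$ so small that, for all such $\tilde g$ and $\tilde X$ and all $\eps\le1$,
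\begin{equation}\label{stab}
\E\|\tilde X-X^{n,\eps}\|_\infty\le\eps^{-1/2}\min\Big(2^{-n},\ r_0\sqrt{\eps_n'}\,e^{-c_0/\eps'_n}\Big).
\end{equation}

This completes the induction. The supports of the $\vartheta_n$ are disjoint, and $a_n\to0$. So $g=\lim_ng_n$ takes values in $[-1,1]$ and is smooth on $\R\setminus\{0\}$. We take $f=f_g$. Note that $g$ and all $g_j$ with $j\ge n$ agree with $g_n$ outside $[-a_{n+1},a_{n+1}]$.

\medskip\noindent\textbf{Step 3.} We verify (i) and (ii). Fix $\eps$. By \eqref{stab}, $\E\|X^{n+1,\eps}-X^{n,\eps}\|_\infty\le\eps^{-1/2}2^{-n}$. Hence $X^{n,\eps}$ converges uniformly, almost surely, to a process $X^\eps$ adapted to the filtration of $b^H$. Its second coordinate $Y$ is $\eps$-admissible, so $Y_t\ne0$ for almost every $t$ by Lemma \ref{osc}. At such times $f_{g_n}(X^{n,\eps}_t)\to f(X^\eps_t)$. By dominated convergence, $X^\eps$ is a strong solution. By \eqref{stab}, every adapted solution is the limit of the $X^{n,\eps}$. This proves (i).

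Now take $\eps=\eps_n$. We have $g(y)=\cos(\lambda_ny)$ for $2a_n'\le|y|\le a_n/2$, and $\cos^2z=\frac12+\frac12\cos2z$. Therefore both coordinates of $X_t^{\eps_n}-\varphi^*_t$ are bounded by $\Theta_n$ up to the first time at which $|Y|=a_n/2$. On the event $\{\Theta_n<a_n/2\}$ this level is never reached. Markov's inequality gives
\[
\PP\big(\|X^{\eps_n}-\varphi^*\|_\infty\ge a_n\big)\le1/n .
\]
Thus $X^{\eps_n}\to\varphi^*$ in probability in the uniform topology. The paths $X^{\eps_n}-\sqrt{\eps_n}\,b^H$ are uniformly Lipschitz, so the convergence also holds in $\hld\beta$ for $\beta<H$.

On the other hand, (b), \eqref{stab} and Markov's inequality give
\begin{equation}\label{rare}
\PP\big(\|X^{\eps_n'}-\varphi^*\|_\infty\le r_0\big)\le2e^{-c_0/\eps_n'} .
\end{equation}

Suppose that an LDP held in one of these topologies, with a rate function $\tilde I$. The upper bound along $(\eps_n)$ shows that $\tilde I$ has infimum $0$ on every closed ball centred at $\varphi^*$. By lower semicontinuity, $\tilde I(\varphi^*)=0$. The lower bound then gives
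\[
\lim_{\eps\to0}\eps\log\PP\big(\|X^\eps-\varphi^*\|_\infty<r_0\big)=0 ,
\]
which contradicts \eqref{rare}. This proves (ii). \qed

\begin{thebibliography}{99}
\bibitem{Bal} P. Baldi, Large deviations for diffusion processes with homogenization and applications, Ann. Probab. 19 (1991).
\bibitem{BD} M. Bou\'e, P. Dupuis, A variational representation for certain functionals of Brownian motion, Ann. Probab. 26 (1998).
\bibitem{BDE} M. Bou\'e, P. Dupuis, R. S. Ellis, Large deviations for small noise diffusions with discontinuous statistics, Probab. Theory Related Fields 116 (2000).
\bibitem{BOQ} R. Buckdahn, Y. Ouknine, M. Quincampoix, On limiting values of stochastic differential equations with small noise intensity tending to zero, Bull. Sci. Math. 133 (2009).
\bibitem{BS} A. Budhiraja, X. Song, Large deviation principles for stochastic dynamical systems with a fractional Brownian noise, arXiv:2006.07683.
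\bibitem{CFV} T. Cass, P. Friz, N. Victoir, Non-degeneracy of Wiener functionals arising from rough differential equations, Trans. Amer. Math. Soc. 361 (2009).
\bibitem{CG} R. Catellier, M. Gubinelli, Averaging along irregular curves and regularisation of ODEs, Stochastic Process. Appl. 126 (2016).
\bibitem{CS} T.-S. Chiang, S.-J. Sheu, Large deviation of diffusion processes with discontinuous drift and their occupation times, Ann. Probab. 28 (2000).
\bibitem{DGLL} K. Dareiotis, M. Gerencs\'er, K. L\^e, C. Ling, Regularisation by Gaussian rough path lifts of fractional Brownian motions, arXiv:2412.01645.
\bibitem{DU} L. Decreusefond, A. S. \"Ust\"unel, Stochastic analysis of the fractional Brownian motion, Potential Anal. 10 (1999).
\bibitem{DE} P. Dupuis, R. S. Ellis, A Weak Convergence Approach to the Theory of Large Deviations, Wiley, 1997.
\bibitem{DEW} P. Dupuis, R. S. Ellis, A. Weiss, Large deviations for Markov processes with discontinuous statistics, I: General upper bounds, Ann. Probab. 19 (1991).
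\bibitem{Fil} A. F. Filippov, Differential Equations with Discontinuous Righthand Sides, Kluwer, 1988.
\bibitem{FS} M. I. Freidlin, R. B. Sowers, A comparison of homogenization and large deviations, with applications to wavefront propagation, Stochastic Process. Appl. 82 (1999).
\bibitem{FW} M. I. Freidlin, A. D. Wentzell, Random Perturbations of Dynamical Systems, Springer, 1984.
\bibitem{FH} P. Friz, M. Hairer, A Course on Rough Paths, 2nd ed., Springer, 2020.
\bibitem{FV06} P. Friz, N. Victoir, A variation embedding theorem and applications, J. Funct. Anal. 239 (2006).
\bibitem{FV} P. Friz, N. Victoir, Multidimensional Stochastic Processes as Rough Paths, Cambridge University Press, 2010.
\bibitem{GG} S. Gailus, I. Gasteratos, Large deviations of slow-fast systems driven by fractional Brownian motion, Electron. J. Probab. 30 (2025).
\bibitem{GM} P. Gassiat, \L. M\k{a}dry, Zero noise limit for singular ODE regularized by fractional noise, arXiv:2401.09970.
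\bibitem{IXY} Y. Inahama, Y. Xu, X. Yang, Large deviation principle for slow-fast system with mixed fractional Brownian motion, arXiv:2303.06626.
\bibitem{KL} A. P. Korostelev, S. L. Leonov, An action functional for a diffusion process with discontinuous drift, Theory Probab. Appl. 37 (1993).
\bibitem{KS} A. Kulik, D. Sobolieva, Large deviation principle for one-dimensional SDEs with discontinuous coefficients, Mod. Stoch. Theory Appl. 3 (2016).
\bibitem{Le} K. L\^e, A stochastic sewing lemma and applications, Electron. J. Probab. 25 (2020).
\bibitem{MS} A. Millet, M. Sanz-Sol\'e, Large deviations for rough paths of the fractional Brownian motion, Ann. Inst. H. Poincar\'e Probab. Statist. 42 (2006).
\bibitem{NO} D. Nualart, Y. Ouknine, Regularization of differential equations by fractional noise, Stochastic Process. Appl. 102 (2002).
\bibitem{YX} X. Yang, Y. Xu, Large deviation principle for slow-fast rough differential equations via controlled rough paths, arXiv:2401.00673.
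\bibitem{YX2} X. Yang, Y. Xu, Large and moderate deviation for rough slow-fast system with level 3 geometric rough path, arXiv:2509.18675.
\end{thebibliography}

\end{document}
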